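\documentclass[10pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{conj}[subsubsection]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}
\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}\nc{\sssec}{\subsubsection}\nc{\on}{\operatorname}
\nc{\kk}{\Bbbk}\nc{\K}{\mathcal K}\renewcommand{\O}{\mathcal O}
\nc{\A}{\mathcal A}\nc{\B}{\mathcal B}\nc{\C}{\mathcal C}\nc{\E}{\mathcal E}\nc{\F}{\mathcal F}
\renewcommand{\P}{\mathcal P}\nc{\V}{\mathcal V}\nc{\W}{\mathcal W}\nc{\Y}{\mathcal Y}
\nc{\bG}{\mathbf G}\nc{\bN}{\mathbf N}\nc{\bP}{\mathbf P}\nc{\Dm}{\mathfrak D}
\nc{\fg}{\mathfrak g}\nc{\fp}{\mathfrak p}\nc{\fn}{\mathfrak n}\nc{\fb}{\mathfrak b}
\nc{\fc}{\mathfrak c}\nc{\fz}{\mathfrak z}\nc{\fa}{\mathfrak a}
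\nc{\FF}{\mathbb F}\nc{\TT}{\mathbb T}\nc{\BS}{\mathbb S}\nc{\Gm}{\mathbb G_m}
\nc{\sN}{\mathsf N}\nc{\sU}{\mathsf U}\nc{\md}{\text{-}\mathrm{mod}}
\nc{\Whit}{\mathsf{Whit}}\nc{\Kir}{\mathsf{Kir}}\nc{\Vect}{\mathsf{Vect}}
\nc{\Hom}{\on{Hom}}\nc{\End}{\on{End}}\nc{\Ind}{\on{Ind}}\nc{\Fun}{\on{Fun}}
\nc{\Sym}{\on{Sym}}\nc{\gr}{\on{gr}}\nc{\tr}{\on{tr}}\nc{\colim}{\on{colim}}
\nc{\QCoh}{\on{QCoh}}\nc{\LS}{\on{LocSys}_n}\nc{\Conn}{\on{Conn}}\nc{\Op}{\on{Op}}
\nc{\Gr}{\on{Gr}}\nc{\Fock}{\on{Fock}}

\begin{document}

\title{The bi-Whittaker category of $GL_n(\!(t)\!)$ and local systems on the punctured disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the DG category of bi-Whittaker $\Dm$-modules on the loop group of $GL_n$ is equivalent to the DG category of quasi-coherent sheaves on the stack of all rank $n$ de Rham local systems on the punctured disk. No restriction is placed on the ramification. This is the equivalence predicted by the local geometric Langlands conjecture; we do not prove that it is monoidal.

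First, we recover the Whittaker category of the loop group as the associated graded of a filtration on modules over the affine mirabolic Lie algebra.

Next, we use free fermions to realize Whittaker modules over this Lie algebra as sheaves on the space of connections with a section.

Finally, we match the filtration with the one given by the degree in the section.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The local geometric Langlands program \cite{FG1} proposes to describe categories acted on by a loop group in terms of local systems on the punctured disk. The Whittaker model is meant to be the bridge between the two. Here we compute, for $GL_n$, the category that acts on all Whittaker models.

\sssec{}
The ground field $\kk$ is algebraically closed of characteristic zero, and $\O=\kk[[t]]$, $\K=\kk(\!(t)\!)$. Categories are DG categories, and functors and $\Hom$ complexes are derived. For actions of loop groups we follow Beraldo \cite{Be}. Loop groups are written in boldface.

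\ssec{The bi-Whittaker conjecture}

Let $G$ be reductive, with maximal unipotent subgroup $N$, and let $\chi$ be the standard non-degenerate character of $\bN$. For a $\bG$-category $\C$, the $(\bN,\chi)$-invariants and coinvariants agree. This is due to Beraldo for $GL_n$ and to Raskin \cite{Ra2} in general. The resulting category $\Whit(\C)$ is a module for
$$
\B:={}^{\bN,-\chi}\Dm(\bG)^{\bN,\chi}.
$$

\begin{conj}[{\cite[Sect.~1.6]{Be}, following \cite{Ga1}}]\label{conj}
The category $\B$ is monoidally equivalent to $\QCoh$ of the stack of de Rham $\check G$-local systems on $\on{Spec}\K$.
\end{conj}

\sssec{}
For tori this follows from Contou-Carr\`ere duality \cite{Bei}. For non-abelian groups, the unipotent part is the subject of \cite{AB,CD}, and the tame part has been treated in the Betti setting \cite{DT}. Raskin \cite{Ra1} showed that the spectral category is compactly generated. A classical limit of local Langlands duality was recently proved over the locus of smooth cameral covers, or smooth spectral covers for $GL_n$ \cite{DFP}. We know of no earlier description of the whole of $\B$ for a non-abelian group. The difficulty is that irregular connections degenerate to tame ones, so that a description one parameter at a time is not enough.

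\ssec{Overview of the results}

From now on $G=GL_n$. Let $\Conn$ be the ind-scheme of connections on $\K^n$, and put $\LS=\Conn/\bG$ and $\A=\QCoh(\LS)$. Let $\Conn_r$ consist of the connections with a pole of order at most $r$. Pull-back along
$$
\iota_r:\Y_r:=\Conn_r/G(\O)\longrightarrow\LS
$$
has a left adjoint $\iota_{r!}$.

On the automorphic side, take the sheaf of differential operators on $G(\O/t^r)$ and form its coinvariants for $\fn(\O/t^r)$ on both sides, against the coefficient of $t^{r-1}$ in the simple roots. After the conjugation of Sect.~\ref{ssec:approx}, this gives an object $\mathcal T_r\in\B$.

\begin{thm}\label{main}
For every $n$ there is an equivalence of DG categories
$$
{}^{\bN,-\chi}\Dm(GL_n(\!(t)\!))^{\bN,\chi}\simeq\QCoh(\LS).
$$
It is obtained from the self-duality of $\B$ and an anti-equivalence between the subcategories of compact objects. The latter matches the connected components of $\bG$ with the weights of the central $\Gm$, and sends $\mathcal T_r$ to a shift of $\iota_{r!}\O_{\Y_r}$ for every $r\geq2$.
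\end{thm}

Taking endomorphisms gives a wildly ramified counterpart of the realization of the quantum Toda lattice in \cite{BF}.

\begin{cor}
For $r\geq2$, the DG algebra $\End(\iota_{r!}\O_{\Y_r})$ is opposite to the bi-Whittaker Hamiltonian reduction of the differential operators on $GL_n(\O/t^r)$.
\end{cor}

\begin{rem}
Theorem \ref{main} is Conjecture \ref{conj} for $GL_n$ at the level of underlying DG categories. The compatibility of our equivalence with the two monoidal structures is not proved here.
\end{rem}

\sssec{}
We enlarge both sides by a vector. Let $P=G\ltimes\kk^n$ be the mirabolic subgroup of $GL_{n+1}$, and let $\P$ be the category of modules over its affine Lie algebra, at the critical level of $\fg$. Let $\E$ be the category of sheaves on the space of pairs (connection, section), where the section need not be flat; see Sect.~\ref{ssec:E}. An oper is such a pair whose section is a cyclic vector.

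\begin{thm}\label{mirabolic}
There is a fully faithful contravariant functor $\BS$ from the compact objects of $\Whit(\P)$ to $\E$. The fiber of $\BS(M)$ at an oper is the complex of maps from $M$ to the corresponding character of the Feigin--Frenkel center.
\end{thm}

The proofs have three stages.

\begin{itemize}
\item The affine mirabolic algebra has a semi-invariant field $\rho(z)$. We filter $\P$ by the order of $\rho(z)$. Beraldo's theorem identifies the associated graded with $\Dm(\bG)_{\bN,\chi}$, so $\Whit(\P)$ has associated graded $\B$.
\item Both $\Whit(\P)$ and $\E$ have a fiber functor built from free fermions. The two functors take explicit objects to the same modules over the same algebra. This leads to Theorem \ref{mirabolic}.
\item The category $\E$ is filtered by the degree in the section, with associated graded $\A$. We show that $\rho(z)$ corresponds to multiplying the section by $t-z$. In degree $k$ this operation is $\prod_{i=1}^k(t_i-z)$ with $t_i$ locally nilpotent, so the two filtrations agree.
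\end{itemize}

\sssec{}
Several ideas come from earlier work. The comparison of explicit generators through a fiber functor follows Raskin \cite{Ra2} and Hilburn--Raskin \cite{HR}; the latter treat rank one connections with a flat section. The $GL_n$-invariants in free fermions were identified with a $\W$-algebra in \cite{FKRW}. Coupling vertex algebras to connections in this context is due to Creutzig--Gaiotto \cite{CG}, and the reduction of a tensor product with an integrable vertex algebra is studied in \cite{ACF}. For Whittaker modules over the finite-dimensional mirabolic algebra, see \cite{Ka}.

\ssec{Detailed contents}

Sect.~\ref{sec:prelim} collects preliminaries. Sect.~\ref{sec:mir} carries out the first stage. Sects.~\ref{sec:ferm} and \ref{sec:spec} construct the two fiber functors and prove Theorem \ref{mirabolic}. Theorem \ref{main} is proved in Sect.~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

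\ssec{Compact approximations}\label{ssec:approx}

Let $E=\kk^n$ and $V=E^*$, and let $v_0,\dots,v_{n-1}$ be the basis dual to $e_n,\dots,e_1$. Put $P=G\ltimes E$ and $N^+=N\ltimes E$, and extend $\chi$ to $\bN^+$ by the residue of the last coordinate. The category $\P=\widehat\fp\md$ is taken in the renormalized sense of \cite{FG2,Ra3}, at the level $\kappa_c=-\frac12\kappa_{\mathrm{Killing}}$ of $\fg$. This level is integral, so $\bP$ acts on $\P$.

Throughout, $r\geq2$. Put $\tau=\on{diag}(t^{nr},\dots,t^r)$. Let $H_r$ be the conjugate by $\tau^{-1}$ of the preimage of $N^+(\O/t^r)$ in $P(\O)$, and let $I_r=H_r\cap\bG$. To work \emph{in the $r$-frame} means to undo this conjugation. We use three known results.

\begin{itemize}
\item[(W1)] \cite[Sect.~7.1]{Be}. For a $\bP$-category, the $(\bN^+,\chi)$-invariants, the $(\bN^+,\chi)$-coinvariants and the $(H_r,\chi)$-invariants are naturally equivalent.
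\item[(W2)] \cite{Ra2}. For a $\bG$-category $\C$, the natural functors $\C^{I_r,\chi}\to\Whit(\C)$ are fully faithful and have continuous right adjoints. Their images generate.
\item[(W3)] \cite{Ra2}. At any level, $\Whit(\widehat\fg\md)$ has a t-structure whose bounded below part is the derived category of discrete modules over the affine $\W$-algebra. The forgetful functor is the Drinfeld--Sokolov functor $\Psi$. After a shift, which we suppress, the functors in (W2) are t-exact. The objects $\W^r=\Ind_{I_r}\chi$ generate the t-structure, form an inverse system of surjections, and satisfy $\Psi=\colim_r\Hom(\W^r,-)$.
\end{itemize}

Here $\Ind$ denotes induction from the Lie algebra of the indicated group. Put $\Kir=\Dm(\bP)_{\bN^+,\chi}$. As a $\bG$-category it is $\Dm(\bG)_{\bN,\chi}$, so $\B\simeq\Whit(\Kir)$. The signs of the characters are immaterial, since the torus changes them.

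\ssec{The Wronskian}

On $\fp^*=\fg\times V$ consider $w(A,v)=\det(v,Av,\dots,A^{n-1}v)$. The group $P$ acts simply transitively on $\{w\neq0\}$. On $\fp^*(\O)$ write $w=\sum w_jt^j$.

\begin{lem}\label{regular}
The sequence $w_0,w_1,\dots$ is regular. So is the sequence of coefficients of $\det(v,\delta v,\dots,\delta^{n-1}v)$, where $\delta=t^r\partial_t+A$.
\end{lem}

\begin{proof}
The locus where $v$ has order $i$ has codimension $ni$. On it, change the basis so that $v=t^iv_0$. Then $w=t^{ni}w(A',v')$, where $v'$ and $A'$ form the last $n-1$ rows of $A$. By induction on $n$, the locus $w\equiv0\bmod t^e$ has codimension $e$. The second sequence has the first as its terms of top degree in $A$.
\end{proof}

\ssec{The energy filtration}\label{ssec:energy}

For $m\in\mathbb Z$ let $L_{r,m}=\bigoplus_kt^{m+rk}\O v_k$, and let $\Lambda_{r,m}\subset E(\K)$ be its annihilator for the residue pairing. These lattices are $I_r$-stable. Define
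$$
X_{r,m}=\Ind_{I_r\ltimes\Lambda_{r,m}}\chi\in\P^{I_r,\chi},
$$
with $\Lambda_{r,m}$ acting by zero. The groups $I_r\ltimes\Lambda_{r,m}$ are pro-unipotent, so by (W2) the $X_{r,m}$ compactly generate $\Whit(\P)$.

\sssec{}
In the $r$-frame, give $xt^j\in\fg(\K)$ the degree $r-1-j$. Grade $E(\K)$ in the same way, with a shift that makes $\Lambda_{r,m}$ its negative part. Brackets lower degrees by $r-1>0$. We obtain non-negative filtrations, called \emph{energy filtrations}, with
$$
\gr\Ind_{I_r}\chi=\Fun(S_r),\qquad \gr X_{r,m}=\Fun(S_r\times V(\O)),\qquad S_r=f+\fb(\O)+t^r\fg(\O).
$$
Here $f$ is the principal nilpotent. The map $G(\O)\times S_r\to\fg(\O)$ is flat, so the $w_j$ remain regular on $S_r\times V(\O)$. Let $\fc\subset f+\fb$ be the space of companion matrices.

\begin{lem}\label{grDS}
Let $M$ be a non-negatively graded $I_r$-module on which, in the $r$-frame, $xt^j$ has degree $-j$. Then $\gr\Psi(\Ind_{I_r}(\chi\otimes M))=\Fun(\fc(\O))\otimes M$.
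\end{lem}

\begin{proof}
The filtration extends to a non-negative one on the BRST complex. The associated graded complex combines the Koszul complex of $f+\fb(\O)\subset S_r$ with the cochain complex of $N(\O)$. Now use $f+\fb\simeq N\times\fc$.
\end{proof}

\ssec{Reconstruction from a fiber functor}\label{ssec:fiber}

Let $\mathcal S$ be a small DG category whose $\Hom$ complexes have an extra grading, the \emph{weight}. We \emph{shear} them: an element of degree $i$ and weight $j$ receives the degree $i+j$. This operation is reversible. Let $\widehat{\mathcal S}\supset\mathcal S$ be the category of graded functors $\mathcal S^{op}\to\Vect$.

A \emph{fiber datum} consists of a pro-object $(X_\nu)$ of $\mathcal S$, up to shifts of weight, and a graded algebra $U$ acting naturally on the cohomology of $\Phi=\colim\Hom(X_\nu,-)$. We require that $\Phi(X)$ lie in degree $0$ for all $X\in\mathcal S$, and that the class of the identity generate $\Phi(X_\nu)$ over $U$. Let $\sU$ be the abelian category of graded $U$-modules that are sums of quotients of weight shifts of the $\Phi(X_\nu)$. Call an object of $\widehat{\mathcal S}$ \emph{complete} if it is right orthogonal to $\ker\Phi$. Complete objects are closed under limits.

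\begin{lem}\label{reconstruct}
The functor $\Phi$ identifies the complete objects $M$ such that $\Phi(M)$ is bounded below with $D^+(\sU)$. Any $M$ with $\Phi(M)$ bounded below maps to a complete object $M'$, with $\Phi(M)\simeq\Phi(M')$ and $\Hom(X,M')=\Hom_{D^+(\sU)}(\Phi X,\Phi M)$ for $X\in\mathcal S$.
\end{lem}

\begin{proof}
The right adjoint $R$ of $\Phi$ is given by $R(C)(X)=\Hom_\kk(\Phi X,C)$. For a graded vector space $C$, the module $\Phi R(C)$ is the cofree object of $\sU$ on $C$. Hence $\Phi$ is fully faithful on the objects $R(C)$. Totalizing complexes of them embeds $D^+(\sU)$ into the complete objects. For $M'$ take the totalization of the cobar complex $(R\Phi)^{\bullet+1}M$. Its terms are uniformly bounded below, so $\Phi$ commutes with the totalization. Thus $\Phi(M)\simeq\Phi(M')$, and $M\simeq M'$ if $M$ is complete.
\end{proof}

\section{The affine mirabolic algebra}\label{sec:mir}

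\ssec{The semi-invariant field}

\begin{lem}\label{rho}
The affine vertex algebra of $\fp$ contains an element $\rho$ with symbol $w_0$. The modes of $\rho(z)=\sum\rho_jz^j$ commute with each other and with $E(\K)$, and
\begin{equation}\label{eq:rho}
[xt^l,\rho_j]=\tr(x)\rho_{j-l}\qquad(x\in\fg).
\end{equation}
They are fixed by the automorphisms $x(z)\mapsto x(z)+\tr(x)\omega(z)$.
\end{lem}

\begin{proof}
Give the fields of $E$ conformal weight $0$. At generic level the vacuum module is a sum of Weyl modules for $\widehat\fg$. Its singular vectors therefore have the character of $\Sym(E\otimes\kk[\partial])$. By the Cauchy formula, a partition $\lambda$ first occurs in conformal weight $\sum(i-1)\lambda_i$. This is $\binom n2$ for both $(1^n)$ and $(2,1^{n-1})$.

Let $\rho$ be the first singular vector of type $(1^n)$. The non-negative modes of $E$ kill it, since otherwise the last one not to do so would give a singular vector of type $(2,1^{n-1})$ and smaller conformal weight. So $\rho$ is a $P(\O)$-semi-invariant with character $\det$. This is a linear condition on a finite-dimensional space, so it has a non-zero solution at every level.

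Since $P(\O)$ has an open orbit in $\fp^*(\O)$, a semi-invariant with character $\det^k$ has symbol proportional to $w_0^k$, and hence conformal weight $k\binom n2$. In particular $\rho$ is unique up to a scalar, which gives the last assertion. The leading singular term of $\rho(z)\rho$ would be a semi-invariant with character $\det^2$ and conformal weight less than $2\binom n2$. So there is no singular term.
\end{proof}

\ssec{The filtration by the order of $\rho$}

Each $\rho_j$ is locally ad-nilpotent. So $M\mapsto M[\rho_j^{-1}]$ is an exact functor on smooth modules, and it extends to a continuous idempotent functor on $\P$. Define
$$
\P_{\geq d}=\{M: M[\rho_j^{-1}]=0\text{ for }j<d\},\qquad \P_d=\{M\in\P_{\geq d}:M=M[\rho_d^{-1}]\}.
$$
Local cohomology along the $\rho_j$ with $j<d$, followed by inversion of $\rho_d$, is a continuous projector onto $\P_d$. Thus $\P_d$ is generated by bounded complexes.

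The identity component of $\bP$ preserves $\P_d$. Indeed, convolutions with a module $M$ are computed by complexes of modules $\O_S\otimes M$, twisted by points $p\in\bP(S)$. Such a twist multiplies $\rho(z)$ by $\det p(z)^{\pm1}$, which is invertible of order $0$ up to nilpotents. Hence $\bP$ acts on $\bigoplus_d\P_d$, and its components permute the summands.

\sssec{}
Write $X=X_{r,m}$. The mode $\rho_{nm+j}$ has energy $j$. It kills the generator $1$ for $j<0$, and has symbol $w_j$ for $j\geq0$. For $d\geq nm$, let $X^{(d)}$ be the quotient of $X$ by the submodule generated by the $\rho_j1$ with $j<d$. By \eqref{eq:rho}, the rule $1\mapsto\rho_d1$ defines an endomorphism of $X^{(d)}$. By Lemma \ref{regular} and induction, $\gr X^{(d)}=\gr X/(w_0,\dots,w_{d-nm-1})$, and
\begin{equation}\label{eq:ses}
0\longrightarrow X^{(d)}\xrightarrow{\ \rho_d\ }X^{(d)}\longrightarrow X^{(d+1)}\longrightarrow0
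\end{equation}
is exact. Let $\C_{\geq d}\subset\Whit(\P)$ be the thick subcategory generated by all $X_{r,m}^{(e)}$ with $e\geq d$. It consists of compact objects.

\begin{prop}\label{quotient}
The category $\Whit(\P_d)$ is the ind-completion of $\C_{\geq d}/\C_{\geq d+1}$.
\end{prop}

\begin{proof}
Consider the telescope of the endomorphism $\rho_d$ of $X^{(d)}$. The mode $\rho_d$ acts on it injectively, as one sees on symbols. The elements divisible by all powers of $\rho_d$ form a submodule, by ad-nilpotence, and it contains the generators. The quotient of the telescope by $X^{(d)}$ is filtered by copies of $X^{(d+1)}$, so it is $\rho_d$-torsion. Hence the telescope is $X^{(d)}[\rho_d^{-1}]$.

It follows by induction that the projector onto $\P_d$ sends $X$ into the subcategory generated by $X^{(d)}[\rho_d^{-1}]$, and to zero if $d<nm$. So these objects compactly generate $\Whit(\P_d)$. They are right orthogonal to $\C_{\geq d+1}$ and differ from $X^{(d)}$ by colimits of objects of $\C_{\geq d+1}$. Therefore they compute the morphisms in the quotient.
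\end{proof}

\sssec{}\label{sssec:a}
Work in the $r$-frame, and write $P_r=P(\O/t^r)$, and similarly for other groups and for Lie algebras. Over $\{w_0\neq0\}$, the congruence subgroup $\ker(P(\O)\to P_r)$ acts transitively on the fibers of $\fp^*(\O)\to\fp^*(\O/t^r)$. Passing to symbols, we see that its invariants in $\Ind_{t^r\fp(\O)}\kk$ and in $X_{r,0}$ are $U(\fp_r)\cdot1$. So $\rho_0$ defines an element of $U(\fp_r)$, and $H^0\End(X_{r,0})$ is the Whittaker reduction
$$
\fa_r=\big(U(\fp_r)/U(\fp_r)(\fn_r-\chi)\big)^{N_r}.
$$
The same holds for $X_{r,m}$, which is a translate of $X_{r,0}$.

\begin{lem}\label{center}
The algebra $\fa_r$ is a noetherian domain, and its skew field of fractions has center $\kk$.
\end{lem}

\begin{proof}
For the Kazhdan filtration, $\gr\fa_r=\Fun((\fc\times V)(\O/t^r))$. The open set $w_0\neq0$ is a Hamiltonian reduction of the open coadjoint orbit, so it is symplectic. Thus the symbol of any non-zero central fraction is a constant. Subtracting this constant leaves a central fraction of negative degree, which must be zero.
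\end{proof}

\ssec{The Kirillov model}

\begin{thm}\label{kirillov}
There is a $\bP$-equivariant equivalence $u:\Kir\to\bigoplus_d\P_d$. It induces $\B\simeq\bigoplus_d\Whit(\P_d)$, and takes $\mathcal T_r$ to a shift of $X_{r,0}[\rho_0^{-1}]$.
\end{thm}

\begin{proof}
\emph{Step 1: the functor.} The module $\Delta_r=\Ind_{H_r}\chi$ compactly generates $\P^{H_r,\chi}$. Its associated graded is $\Fun(\chi+\mathfrak h_r^\perp)$. This affine space lies in $\{w\neq0\}$, and $H_r$ acts simply transitively on it. Hence $\End(\Delta_r)=\kk$ and $\P^{H_r,\chi}\simeq\Vect$.

The module $\Delta_r$ is a quotient of $X_{r,0}$. So $\rho_01$ is a multiple of $1$, and it is non-zero because its symbol is. Thus $\Delta_r\in\P_0$. By (W1), $\Kir\simeq\Dm(\bP)_{H_r,\chi}$, and the equivariant functors $\Kir\to\bigoplus\P_d$ form the category $\Vect$. Let $u$ be a generator. For every $r$ it sends the delta object at $H_r$ to a shift of $\Delta_r$.

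\emph{Step 2: $u$ preserves compactness.} Let $\mathcal D$ be the sheaf of $\chi$-twisted differential operators on $P_r/N_r^+=G_r/N_r$, viewed as an object of $\Kir$. Up to a shift and a twist by a character, $u(\mathcal D)$ is induced from the $\fp_r$-module $\Gamma(\mathcal D)$. As in Step 1, the fiber $\Ind_{N_r^+}\chi$ of $\mathcal D$ is the regular representation of $N_r^+$. So $\Gamma(\mathcal D)$ is the regular representation of $P_r$.

The map $U(\fp_r)\to\Gamma(\mathcal D)$ is injective, since the associated variety of its kernel contains $\chi$, and therefore the open orbit. It sends $\rho_0$ to a multiple of the invertible function $\det$. Symmetrization identifies $U(\fp_r)$ with $\Sym(\fp_r)$ as a $P_r$-module. Hence a finite-dimensional $P_r$-module $M$ has as many maps to $U(\fp_r)[\rho_0^{-1}]$ as to $\Sym(\fp_r)[w_0^{-1}]=\Fun(P_r)$, namely a space of dimension $\dim M$. Therefore
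$$
\Gamma(\mathcal D)=U(\fp_r)[\rho_0^{-1}].
$$
So $u(\mathcal D)$ is compact in $\P_0$. Taking $(\fn_r,\chi)$-coinvariants computes the image of $\mathcal T_r$.

The object $\mathcal D$ is weakly $G(\O)$-equivariant in the $r$-frame, so it can be convolved with coherent sheaves on the affine Grassmannian $\Gr$. These convolutions generate $\Dm(\bG)_{I_r,\chi}$, because $\bG/I_r\to\Gr$ is quasi-affine. As $r$ varies they generate $\Kir$, by (W2). Convolution with a coherent sheaf preserves compactness because $\Gr$ is ind-proper. So $u$ takes a set of compact generators to compact objects.

\emph{Step 3: $u$ is fully faithful.} By Step 2 the right adjoint $u^R$ is continuous. It is then automatically equivariant \cite{Ga2}. If a double coset $H_rpH_r$ supports a bi-equivariant object, then $p(\chi+\mathfrak h_r^\perp)$ meets $\chi+\mathfrak h_r^\perp$. This forces $p\in H_r$, since $P$ acts freely on $\{w\neq0\}$. So the equivariant endofunctors of $\Kir$ form $\Vect$. The unit $\on{id}\to u^Ru$ is then the isomorphism $\kk\to\End(\Delta_r)$.

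\emph{Step 4: $u^R$ is conservative.} For a category $\C$ acted on by $GL_m(\K)\ltimes\K^m$, let its \emph{derivative} $\C'$ be the category of $(\K^m,\chi)$-invariants. It is acted on by $GL_{m-1}(\K)\ltimes\K^{m-1}$. Let $K_l\subset GL_m(\O)$ be the $l$-th congruence subgroup, and $K_l'$ its intersection with the latter group. The Fourier transform and the theorem on transitive actions \cite[Sects.~5, 6.4]{Be} give
$$
(\C')^{K_l'}\simeq\C^{K_l\ltimes t^{-l}\O^m,\chi}\subset\C^{K_l\ltimes t^l\O^m}.
$$
They also show that $\K^m$ acts trivially on $\C$ if $\C'=0$. Indeed, $\C$ then vanishes over each orbit $t^a(\O^m\setminus t\O^m)$ of $GL_m(\O)$.

The $n$-th derivative of $\ker u^R$ is zero, by (W1) and Step 1. Suppose $\ker u^R\neq0$. Then some iterated derivative $\C=\bigoplus\C_d$ is non-zero and has a trivial action of $\K^m$, with $m\geq1$. Choose $l$ and $d$ with $\C_d^{K_l}\neq0$. The central element $t\in GL_m(\K)$ shifts $d$ by $\pm m$, so the same $l$ works for arbitrarily negative $d$. Iterating the display, we find that $\P_d$ has non-zero invariants under the $l$-th congruence subgroup of $P(\O)$ for arbitrarily negative $d$. This is impossible, because $\rho_j$ kills the generator of $\Ind_{t^l\fp(\O)}\kk$ for $j\ll0$.
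\end{proof}

\section{Free fermions}\label{sec:ferm}

For a lattice $L$ in a Tate module, let $\Fock_L$ be the semi-infinite wedge space with vacuum $|L\rangle$, and let $b(x)$ be the operator of wedging with $x$. For $L\subset L'$ we have $\Fock_L=\Fock_{L'}\otimes\det(L'/L)$. We omit $L$ when it is a fixed lattice. Let $\FF$ be the vertex superalgebra of $n$ pairs of free fermions.

\ssec{Drinfeld--Sokolov reduction with fermions}

Let $\mathbb V$ be the vertex algebra of $\fg$ at the critical level, with center $\fz$. Let $\fg(\K)$ act on $\FF$ through $V(\K)$. The total currents in $\mathbb V\otimes\FF$ have level $\kappa_c+\tr$. Let $\mathsf L$ be their Sugawara element. Then $D=\partial-\mathsf L_{-1}$ is a derivation that kills the total currents. It therefore acts on
$$
\TT=\Psi(\mathbb V\otimes\FF),
$$
where it kills the $\W$-algebra $\W$ of level $\kappa_c+\tr$ and restricts to $\partial$ on $\fz$. The fermion attached to $v_0$ commutes with $\fn(\K)$, so it defines $b_0\in\TT$. Put $b_k=D^kb_0$.

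Let $R$ be the differential ring of functions on the jets of $v\in\kk^n$, with the Wronskian inverted. The ring $R^{GL_n}$ is freely generated, as a differential ring, by the coefficients in $\partial^nv=\sum a_k\partial^kv$.

\begin{prop}\label{PV}
There is an isomorphism $\TT\simeq(\FF\otimes R)^{GL_n}$. It takes $\fz$ to $R^{GL_n}$, the algebra $\W$ to $\FF^{GL_n}$, and $b_k$ to $b(\partial^kv)$.
\end{prop}

\begin{proof}
The PBW filtration of $\mathbb V$ induces a Kazhdan filtration with $\gr\TT=\Fun(\fc(\O))\otimes\FF$; compare \cite{ACF}. On symbols, $D$ acts on the fermions through the companion matrix. So the $b_k$, the analogous elements $c_k$ of charge $-1$, and $\fz$ freely generate $\TT$. The generators of $\W$ have as symbols the coordinates of $\fc$.

Next we compute the spectrum of the operator $\mathsf L_0$ of $\W$. Give the fermions conformal weight $\frac12$. By bosonization and the Weyl character formula, the Weyl module of highest weight $\lambda$ occurs in the character of $\mathbb V\otimes\FF$ with multiplicity
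$$
m_\lambda=q^{|\lambda|^2/2}\prod_{i<j}(1-q^{\lambda_i-\lambda_j+j-i})\prod_{l\geq1}(1-q^l)^{-n}.
$$
The functor $\Psi$ is exact on $G(\O)$-integrable modules \cite{Ra2}. The reduction of this Weyl module has lowest $\mathsf L_0$-eigenvalue $|\lambda|^2/2$, with multiplicity one. So all eigenvalues on $\TT$ are non-negative, and those in charge $\pm2$ are at least $1$. The series $m_0$ is the character of $\fz$, and $m_V=m_E=q^{1/2}(1+\dots+q^{n-1})m_0$. Hence the generalized eigenspaces for $0$ and $\frac12$ are $\fz$ and $\bigoplus_k(\fz b_k\oplus\fz c_k)$.

Let $x,y$ lie in the second space. Then
$$
[\mathsf L_0,x_{(j)}]=-(j+\tfrac12)x_{(j)}-(Dx)_{(j+1)}.
$$
This space is $D$-stable and finitely generated over $\fz$, so $(D^ix)_{(j+i)}y=0$ for $i\gg0$. By descending induction, $x_{(j)}y$ involves only eigenvalues at most $-j$. Thus the only singularities are simple poles between elements of opposite charge, with residues in $\fz$. The resulting pairing is perfect, as one sees on symbols. So $\TT=\fz\otimes\FF$, where $\FF$ is generated by the $b_k$ and the dual basis.

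Write $Db_{n-1}=\sum a_kb_k$. The symbols of the $a_k\in\fz$ are the coordinates of $\fc$, so the $a_k$ freely generate $\fz$. The algebra $(\FF\otimes R)^{GL_n}$ has the same presentation, and $D$ corresponds to $1\otimes\partial$. The kernel of this derivation is $\FF^{GL_n}$. It contains $\W$, and both have character $m_0$.
\end{proof}

\sssec{}\label{sssec:U}
Let $U$ be the tensor algebra on $(\W\oplus\bigoplus_k\kk b_k)[t^{\pm1}]$. It acts on $\TT$-modules through modes. We give $\W$ weight $0$ and $b_k$ weight $-1$.

Let $\Op$ be the ind-scheme of pairs $(\nabla,v)$ with invertible Wronskian. Its coordinates are given by $\nabla^nv=\sum a_k\nabla^kv$ with $a_k\in\K$. Let $\Op_r$ be defined by $a_k\in t^{-r(n-k)}\O$. Discrete $\fz$-modules are discrete $\Fun(\Op)$-modules. For such a module $\sN$, the algebra $U$ acts on $\sN\otimes\Fock$, where we identify $v_k$ with $\nabla^kv$. Put
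$$
M_{r,m}=U\cdot\big(1\otimes|L_{r,m}\rangle\big)\subset\Fun(\Op_r)\otimes\Fock.
$$

\ssec{The automorphic fiber functor}

The modules $X_{r,m}$ are graded, with $E$ in weight $1$. Let $\mathcal S$ be the full subcategory of $\Whit(\P)$ that they span. In this subsection all degrees are sheared.

Semi-infinite cohomology along $E(\K)$ is the functor $\mathsf K(M)=(M\otimes\Fock,\sum e_\alpha\otimes b(e^\alpha))$, where $e_\alpha$ and $e^\alpha$ are dual bases of $E(\K)$ and $V(\K)$. It takes values in $\widehat\fg$-modules of level $\kappa_c+\tr$. It is $\bG$-equivariant, being dual to inflation under the equivariant semi-infinite duality of \cite[Sect.~9]{Ra3}. Put $\Phi=\Psi\circ\mathsf K$. The total currents and the $b(x)$ supercommute with the differential, so $U$ acts on the cohomology of $\Phi$.

For a discrete $\Fun(\Op)$-module $\sN$, let $\widetilde\sN\in\Whit(\P)$ be the inflation of the object attached to $\sN$ by (W3).

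\begin{prop}\label{aut}
The pair $(\Phi,U)$ is a fiber datum, with $\Phi(X_{r,m})=M_{r,m}$ and $\Phi(\widetilde\sN)=\sN\otimes\Fock$. The objects $X_{r,m}$ and $\widetilde\sN$ are complete. If $\sN$ is injective, then $\Hom_{D^+(\sU)}(M_{r,m},\sN\otimes\Fock)$ lies in degree $0$.
\end{prop}

\begin{proof}
The complex $\mathsf K(M)$ is the union over $m$ of the Chevalley complexes of the $\Lambda_{r,m}$. Hence
$$
\Hom(\W^r,\mathsf KM)=\colim_m\Hom(X_{r,m},M),
$$
up to shifts of weight. By (W3), $\Phi$ is pro-represented by the $X_{r,m}$.

Write $L=L_{r,m}$ and $\Lambda=\Lambda_{r,m}$. The complex $\mathsf K(X_{r,m})$ is induced from the $I_r$-complex $\chi\otimes\Sym(E(\K)/\Lambda)\otimes\Fock$. The latter is a Koszul resolution of $\chi\otimes\bigwedge(V(\K)/L)|L\rangle$. By exactness of $\Psi$, we get an embedding
$$
\Phi(X_{r,m})\subset\Psi(\Ind_{I_r}\chi\otimes\Fock).
$$
Grade $\Fock$ by energy relative to $|L\rangle$. By Lemma \ref{grDS}, the associated graded of this embedding is
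$$
\Fun(\fc(\O))\otimes\textstyle\bigwedge(V(\K)/L)\subset\Fun(\fc(\O))\otimes\Fock.
$$
The modes of $\TT$ of negative energy kill $1\otimes|L\rangle$. So the larger module is $\Fun(\Op_r)\otimes\Fock$. The symbols of the modes of $\W$ and of the $b_k$ generate the smaller one. Hence it is $M_{r,m}$.

Any $\TT$-module is a tensor product with $\Fock$, so $\Phi(\widetilde\sN)=\sN'\otimes\Fock$. The functor $\sN\mapsto\sN'$ is exact, continuous and $\Fun(\Op)$-linear. We have just seen that it fixes each $\Fun(\Op_r)$. So it is the identity.

The complex $\Hom(X_{r,m},M)$ is filtered, with graded pieces
$$
\Hom_{\widehat\fg}(\W^r,M)\otimes\textstyle\bigwedge^p(V(\K)/L),
$$
and the exterior factor has sheared degree $0$. So the $X_{r,m}$ and $\widetilde\sN$ are coconnective for the t-structure generated by $\mathcal S$. Moreover, $\Hom(X_{r,m},\widetilde\sN)$ lies in degree $0$ if $\sN$ is injective.

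The functor $\Phi$ is t-exact. To prove completeness, it remains to see that $\Phi$ is conservative on coconnective objects $M$. The complex $\Hom(X_{r,m+1},M)$ has a finite filtration starting with $\Hom(X_{r,m},M)$, whose graded pieces are weight shifts of the latter. So $\mathsf KM$ is coconnective, and the maps
$$
H^0\Hom(X_{r,m},M)\to H^0\Hom(\W^r,\mathsf KM)\to H^0\Phi(M)
$$
are injective, the second by (W3). This proves conservativity. The last assertion follows from Lemma \ref{reconstruct}.
\end{proof}

\section{Connections with a section}\label{sec:spec}

\ssec{The main definitions}\label{ssec:E}

For an affine scheme $S\to\LS$, let $\V$ be the tautological $\O_S(\!(t)\!)$-module. View it as the union of the total spaces $i_L:L\to\V$ of its lattices, and form $\colim_L\QCoh(L)$ along push-forwards. This defines a sheaf of categories on $\LS$. Let $\E$ be its category of global sections. We have the projection $p_*:\E\to\A$ and the push-forward $0_*:\A\to\E$ along the zero section.

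Given $v\in\V$ and a lattice $L_0$, the \emph{fiber} of $M\in\E$ is
$$
v^*i_{L'}^!M\otimes\det(L'/L_0)[-\on{rk}(L'/L_0)].
$$
Here $L'\supset L_0$ is any lattice containing $v$; the result does not depend on it.

\sssec{}
The map $\Conn/G(\O)\to\LS$ is a $\Gr$-bundle. Inside it, $\Y_r$ is the zero locus of the section $\nabla$ of $\mathcal N_r=\Hom(L,\V/t^{-r}L)$. Since $\Gr$ is ind-proper and $\QCoh(\Gr)\simeq\on{IndCoh}(\Gr)$ \cite{GR}, the functor $\iota_r^*$ has a left adjoint for any sheaf of categories. For an object $M$ that extends to $\Conn/G(\O)$, it is given by
$$
(\iota_{r!}M)|_S=\Gamma\big(\Gr_S,\ \omega_{\Gr}\otimes\Sym(\mathcal N_r[-1])\otimes M\big),
$$
with the Koszul differential. By \cite{Ra1}, the functor $\Gamma(\Y_r,-)$ has finite cohomological dimension, and vector bundles compactly generate $\QCoh(\Y_r)$. So the objects
$$
Y_{r,m}=\iota_{r!}\big(\O_{t^{-m}L}\otimes\det(L/tL)^{-m}[nm]\big)\in\E
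$$
are compact. The complex $\Hom(Y_{r,m},M)$ is the cohomology of the fibers of $M$ over the stack
$$
Z_{r,m}=\{(L,\nabla,v):\ t^r\nabla L\subset L,\ v\in t^{-m}L\}.
$$
The fiber of $Y_{r,m}$ at $(v,L_0)$ is
\begin{equation}\label{eq:fiber}
\Gamma\big(\Gr_S,\ \omega_{\Gr}\otimes\Sym((\mathcal N_r\oplus\V/t^{-m}L)[-1])\otimes\det(L:L_0)[-\dim(L:L_0)]\big),
\end{equation}
with the Koszul differential of $(\nabla,v)$.

The complexes $\Hom(Y_{r,m},Y_{r',m'})$ are graded by the components of $\Gr$, compatibly with composition. We take $-\dim(L:L_0)$ as the weight. Shearing removes the last shift in \eqref{eq:fiber}. For the rest of this section, fibers and $\Hom$ complexes are sheared.

\begin{lem}\label{bounded}
The fibers of $Y_{r,m}$ have Tor-amplitude at least $-rn^2$. The unsheared complexes $i_{L'}^!Y_{r,m}|_S$ are bounded below, uniformly in $L'$.
\end{lem}

\begin{proof}
For any connection over a field, the lattices preserved by $t^r\nabla$ form a family of dimension at most $rn^2$ \cite[Sect.~4]{FZ}. Take a projective subscheme of $\Gr$, a sufficiently large finite Koszul complex for $\nabla$ on it, and a vector bundle. The cohomology of their tensor product is then a perfect complex on $S$ in degrees at most $rn^2$. Both complexes in the lemma are built, up to a fixed shift, from the duals of such complexes by extensions, shifts to the right and filtered colimits.
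\end{proof}

\ssec{Sections of the Fock sheaf}

The $Y_{r,m}$ form a direct system as $r$ and $m$ increase. Let $\F$ be the colimit. The Koszul factor in \eqref{eq:fiber} disappears in the colimit. By the Borel--Weil theorem for $\Gr$ \cite{Ku}, together with bosonization for the center, the fiber of $\F$ is $\Fock_{L_0}$.

Twist $\FF\otimes\Fun(\O^n)$ by a family of local systems. The result is a chiral algebra on the punctured disk, which acts on $\F$ and contains the untwisted algebra of $GL_n$-invariants. So $U$ acts on $\F$, by Proposition \ref{PV}. No higher coherence is needed, since each weight component is locally a flat module placed in a single degree. Over $\Op$, this is the action of Sect.~\ref{sssec:U}.

\begin{prop}\label{sections}
Restriction to the open substack $\Op_r\subset Z_{r,m}$ gives $\Hom(Y_{r,m},\F)\simeq M_{r,m}$.
\end{prop}

\begin{proof}
Restriction is injective on $H^0$. So we must show that there is no higher cohomology and that the vacuum generates $H^0$. After rescaling $v$ we may take $m=0$.

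Filter by the degree in the matrix $A$ of $t^r\nabla$. The symbols of the modes of $b_k$ are the operators $b(t^jA^kv)$. The element $\sum{:}b\,\partial^{i-1}c{:}$ of $\FF^{GL_n}$ has as symbol a non-zero multiple of $\tr A^i$, which comes from the contraction of $b$ with $c$. Put $\Y=\fg(\O)/G(\O)$, and let $L^\vee$ be the continuous $\kk$-dual of $L$. It suffices to prove the following claim.

\emph{The complex $\Gamma(\Y,\Fock_L\otimes\Sym^kL^\vee)$ lies in degree $0$. It is spanned over $\Fun(\fc(\O))$ by the sections}
\begin{equation}\label{eq:wedge}
v\longmapsto g_1(A)v\wedge\dots\wedge g_k(A)v\wedge|L\rangle,\qquad g_i\in\K[x].
\end{equation}

For $k=0$ the vanishing is \cite[Theorem E]{FGT}, which states that $H^{>0}(\fg(\O),\fg;\mathbf H\otimes\Fun(\fg(\O)))=0$ for an integrable highest weight module $\mathbf H$ of positive level. At a diagonal $A$, an invariant section is fixed by the arcs into the torus, so it is a multiple of $|L\rangle$. By density it is a multiple of $|L\rangle$ everywhere, and the coefficient lies in $\Fun(\fg(\O))^{G(\O)}=\Fun(\fc(\O))$.

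For general $k$ we use Hecke modifications. Consider the stack of $A$-stable pairs $L\subset L'$ such that $\ell=L'/L$ is a line, on which $t$ acts by a formal parameter $z$. Let $\pi$ and $\pi'$ be its projections to the stacks of $(L,A,z)$ and $(L',A,z)$. Each is a base change of the partial Grothendieck--Springer map for $\mathbb P^{n-1}$. Hence
$$
\pi'_*\O=\O[x]/\det(x-A(z)),\qquad\pi_*\ell^{-1}=L^*_z,
$$
where $L^*_z$ is the fiber at $z$ of the dual lattice. The second formula follows from the Koszul resolution and the acyclicity of $\Omega^j_{\mathbb P^{n-1}}(1)$ for $j>0$.

Now take the $k$-fold derived fiber product, which classifies chains $L\subset L_1\subset\dots\subset L_k$. Keep the names $\pi,\pi'$ for its two extreme projections, and put $\lambda=\det(L_k/L)^{-1}$. Since $\Fock_L\otimes\lambda=\Fock_{L_k}$, the case $k=0$ gives
\begin{equation}\label{eq:hecke}
\Gamma(\Y,\Fock_L\otimes\pi_*\lambda)=\Fun(\fc(\O))[[z_1,\dots,z_k]][x_1,\dots,x_k]\big/\big(\det(x_i-A(z_i))\big)\cdot|L_k\rangle.
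\end{equation}
Pushing forward one step at a time, and using $L_i^*\to L^*$, we get a map $\pi_*\lambda\to\bigotimes_iL^*_{z_i}$. The Pl\"ucker sections give a map $\bigwedge^k_\kk L^*\to\pi_*\lambda$. The composite is antisymmetrization. So $\bigwedge_\kk^kL^*$ is a direct summand of $\pi_*\lambda$, as a module over the symmetric functions in the $z_i$.

Take local cohomology at $z_1=\dots=z_k=0$. This turns $\bigwedge_\kk^kL^*$ into $\Sym^kL^\vee$, so the vanishing follows from \eqref{eq:hecke}. It remains to identify the sections. The element $\prod g_i(z_i,x_i)|L_k\rangle$ maps to the tensor
$$
(u_1,\dots,u_k)\longmapsto\bigwedge_i\frac{g_i(z_i,A(z_i))u_i}{t-z_i}\wedge|L\rangle.
$$
Indeed, this identity is algebraic in the $z_i$, and it is clear when they are distinct and the $A(z_i)$ are regular semisimple. Taking residues in the $z_i$ gives \eqref{eq:wedge}.
\end{proof}

Thus $(\Hom(-,\F),U)$ is a fiber datum on the opposite of the category spanned by the $Y_{r,m}$. It has the same cyclic modules as the datum of Proposition \ref{aut}, and hence the same category $\sU$.

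\ssec{Restriction to opers}

For a discrete $\Fun(\Op)$-module $\sN$ and $M\in\E$, let $J_\sN(M)$ be the tensor product of $\sN$ with the fiber of $M$ over $\Op$. In particular $J_\sN(\F)=\sN\otimes\Fock$. Call $\sN$ \emph{cofree} if it is the space of continuous maps from $\Fun(\Op)$ to a vector space $C$.

\begin{prop}\label{opers}
The complex $J_\sN(Y_{r,m})$ lies in non-negative degrees. If $\sN$ is cofree, it lies in degree $0$ and maps isomorphically onto the space of $U$-linear maps $M_{r,m}\to\sN\otimes\Fock$.
\end{prop}

\begin{proof}
Again we may take $m=0$. Put $\delta=t^r\nabla$ and use the basis $v,\delta v,\dots,\delta^{n-1}v$, which spans $L_0=\O^n$. The coordinate $a=\delta^nv$ identifies $\Op$ with $\K^n$ and $\Op_r$ with $\O^n$.

\emph{Step 1: the zero locus.} The equations in \eqref{eq:fiber} say, successively, that $L\supset L_0$, that $a\in L$, and that the map $L/L_0\to\K^n/L$ induced by $\delta$ vanishes. The first two groups of equations transversally cut out the total space of $L$ over the formal Quot scheme of lattices containing $L_0$. The last is a section of the tangent bundle of this Quot scheme. Let $Q^e$ be the part of the zero locus where $L/L_0$ has length $e$, and let $\lambda=\det(L/L_0)^{-1}$. We shall see that the last section is regular. Grothendieck duality then identifies $J_\sN(Y_{r,0})$ with the complex of continuous derived $\Fun(\Op)$-linear maps
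\begin{equation}\label{eq:dual}
\bigoplus_e\Hom\big(\Gamma(Q^e,\lambda),\sN\big).
\end{equation}
The non-polar coefficients of $a$ and the Pl\"ucker sections give a map
\begin{equation}\label{eq:plucker}
\Fun(\Op_r)\,\widehat\otimes\,\textstyle\bigwedge^e_\kk(\O^n)\longrightarrow\Gamma(Q^e,\lambda).
\end{equation}
We claim that it is an isomorphism of pro-objects.

\emph{Step 2: a model of finite type.} Use $L_0=\kk[t]^n$ and the Quot scheme of the affine line, which is smooth of dimension $ne$. Let $\varphi\in\mathbb A^e$ be the characteristic polynomial of $t$ on $L/L_0$. The last equation depends only on the class of $a$ in $L/\varphi L_0$. So it defines a subscheme $Q$ of the total space of $L/\varphi L_0$, which is projective over the space of pairs $(\varphi,\ a\in\varphi^{-1}L_0/\varphi L_0)$. The space $Q^e$ is the completion of $Q$ along $\varphi=t^e$, times an infinite-dimensional affine space.

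Replace $t^r\partial_t$ by $\hbar t^r\partial_t$ to get a family $Q_\hbar$. Rescaling $\delta$ gives a $\Gm$-action on the family. It fixes $\varphi$ and has positive weights on $\hbar$ and $a$.

\emph{Step 3: the fiber $\hbar=0$.} Here the stability of $L$ forces $a\in L_0$, and $L_0$ is the structure sheaf of the spectral curve $\Sigma\subset\mathbb A^2$ defined by $a$. By duality on $\Sigma$, the choice of $L$ is that of a subscheme of $\Sigma$ of length $e$. So $Q_0$ is an affine bundle over an open subset of $\on{Hilb}^e(\mathbb A^2)$. It is smooth and irreducible, of the expected dimension $ne+e$. By adjunction its canonical bundle is $\lambda$. It is generically finite over the space of pairs $(\varphi,\ a\in L_0/\varphi L_0)$. By the Grauert--Riemenschneider theorem, $\lambda$ has no higher cohomology.

On this base, the Pl\"ucker map has locally free source and torsion-free target. Lift $a$ to polynomials of large degree. Outside codimension $2$, the curve $\Sigma$ is smooth above the roots of $\varphi$. There the Pl\"ucker map is the usual isomorphism between $\bigwedge^e\Gamma(\omega_\Sigma)$ and the sections of the tautological determinant on $\Sym^e\Sigma$. Hence it is an isomorphism everywhere.

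\emph{Step 4: deformation.} By Step 3 and the $\Gm$-action, the whole family has the expected dimension and is flat over $\hbar$. By the graded Nakayama lemma, $\lambda$ has no higher cohomology on it, and its sections reduce modulo $\hbar$ to those of Step 3. The latter are flat over the space of $\varphi$, so the sections remain $\hbar$-flat modulo each power of the ideal of $\varphi=t^e$. The map \eqref{eq:plucker} is linear over the functions of $\varphi$. The graded Nakayama lemma now shows that it is an isomorphism modulo each such power. Setting $\hbar=1$ and using the theorem on formal functions proves the claim.

\emph{Step 5: conclusion.} The assertions about degrees follow from \eqref{eq:dual}. Let $\sN$ be cofree. Then $J_\sN(Y_{r,0})$ is the space of continuous maps to $C$ from the source of \eqref{eq:plucker}, summed over $e$. It maps to the space of vectors $\xi\in\sN\otimes\Fock$ killed by the annihilator of the generator of $M_{r,0}$.

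Such a $\xi$ is killed by $b(L_0)$. So it is a continuous map $\Fun(\Op)\,\widehat\otimes\bigwedge(\O^n)\to C$. It is also killed by the modes of $\W$ whose Kazhdan symbols are the polar coefficients of $a$. For fixed $e$ the Kazhdan degree is bounded below. By induction on this degree, $\xi$ is determined by its restriction to the source of \eqref{eq:plucker}. So the map from $J_\sN(Y_{r,0})$ is bijective.
\end{proof}

\ssec{Proof of Theorem \ref{mirabolic}}

Regard $J_\sN$ and $\Hom(Y_{r,m},-)$ as functors on the objects $Y_{r',m'}$. For cofree $\sN$, the map from $J_\sN$ to its completion is an isomorphism, by Lemma \ref{reconstruct}, Proposition \ref{opers} and the last assertion of Proposition \ref{aut}. Taking cofree resolutions shows that every $J_\sN$ is complete.

Write $Z_{r,m}=\on{Spec}(B)/G(\O)$, and let $w_0,w_1,\dots\in B$ now denote the coefficients of the Wronskian. By Lemma \ref{regular}, $B$ has the Cousin resolution with terms
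$$
B^e=H^e_{(w_0,\dots,w_{e-1})}(B)[w_e^{-1}].
$$
By Lemma \ref{bounded}, this resolution still converges after tensoring with the fiber of $Y_{r',m'}$. On the formal neighborhood of the $e$-th stratum, the Wronskian is an invertible Laurent series. So this neighborhood maps to $\Op$, and $B^e$ is a discrete $\Fun(\Op)$-module.

Computing $G(\O)$-cohomology by the cobar complex, we have expressed $\Hom(Y_{r,m},-)$ as a limit of extensions of shifts of functors $J_\sN$. Hence it is complete.

By Lemma \ref{reconstruct}, the category spanned by the $X_{r,m}$ and the opposite of the one spanned by the $Y_{r,m}$ are both the full subcategory of $D^+(\sU)$ on the $M_{r,m}$. Undo the shearing, forget the weights and pass to thick closures. This gives $\BS$, with $\BS(X_{r,m})=Y_{r,m}$ up to a shift. The objects $\widetilde\sN$ and $J_\sN$ correspond to the same module $\sN\otimes\Fock$. Thus $\Hom(M,\widetilde\sN)=J_\sN(\BS M)$, which contains the assertion on fibers. \qed

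\section{Proof of the main theorem}\label{sec:proof}

Degrees are no longer sheared. Write $\A=\bigoplus\A_d$ according to the action of the central $\Gm$, with $L^\vee$ in degree $1$. Let $T=p_*\circ\BS$, with components $T_d$. Up to a shift,
\begin{equation}\label{eq:T}
T_{nm+k}(X_{r,m})=\iota_{r!}\big(\Sym^kL^\vee\otimes\det(L/tL)^{-m}\big).
\end{equation}

\ssec{Objects of a single degree}

Call $M\in\E$ \emph{bounded} if, for each $S$, the complexes $i_L^!M|_S$ are bounded below uniformly in $L$. By Lemma \ref{bounded}, the objects in the image of $\BS$ are bounded, and so are the telescopes of their endomorphisms.

\begin{lem}\label{pure}
Let $M$ be bounded, with $p_*M\in\bigoplus_{e\geq d}\A_e$. Then $\Hom(M,0_*a)=\Hom((p_*M)_d,a)$ for all $a\in\A_d$. If $p_*M\in\A_d$, then $M\simeq0_*p_*M$.
\end{lem}

\begin{proof}
We work $\Gm$-equivariantly over each $S$. Bounded objects are bounded below complexes of discrete graded $\Fun(\V)$-modules. The formula holds for the modules $\O_L$ generated in a degree at least $d$, by the Koszul resolution. The object $0_*a$ is the limit of its truncations, so we may assume that $a$ is bounded below. Now resolve $M$ by sums of such modules. The second assertion follows, since $p_*$ is conservative on bounded objects.
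\end{proof}

\ssec{The spectral meaning of $\rho$}

Fix $c\geq1$ and work over $\kk[z]/z^c$, where $t-z$ is an invertible Laurent series. For $M\in\P$, let $\Sigma_cM$ be $M[z]/z^c$, with $xt^j$ acting by $xt^j+\tr(x)z^j$ for $j\geq0$. On $\E$, let $\Sigma_c$ be extension of scalars followed by transport along $\nabla\mapsto\nabla+d\log(t-z)$.

Both operations twist the fiber functors by the same automorphism of $U$. Indeed, the formula for the Sugawara element shows that the first one fixes $b_0$ and replaces $D$ by $D+(t-z)^{-1}$ in charge $1$. Both preserve complete objects, because their left adjoints are the inverse twists. A t-exact functor on $D^+(\sU)$ is determined by its restriction to $\sU$. Hence $\BS$ commutes with $\Sigma_c$, compatibly with $z$ and with the change of $c$.

\sssec{}
The gauge transformation $t-z$ identifies $\Sigma_c$ on $\E$ with the push-forward along $v\mapsto(t-z)v$. So $T\Sigma_c\simeq T[z]/z^c$. A morphism $\alpha:\Sigma_cM\to M$ therefore defines a truncated power series $\alpha(z)$ of endomorphisms of $T(M)$.

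For $X=X_{r,m}$ we have two such morphisms. The restriction $\O_L\to\O_{(t-z)L}$ gives $\gamma:\Sigma_cX\to X$. On \eqref{eq:T},
$$
\gamma(z)=\prod_{i=1}^k(t_i-z),
$$
where $t_i$ is the locally nilpotent action of $t$ on the $i$-th factor $L^\vee$. On the other hand, by Lemma \ref{rho}, the formula
$$
1\otimes z^{c-1-j}\longmapsto\rho_{nm+j}1
$$
defines morphisms $\varrho:\Sigma_cX^{(d)}\to X^{(d)}$. They are compatible with both maps in \eqref{eq:ses}.

\begin{prop}\label{match}
On $T(X)$ we have $\varrho(z)=\theta(z)\gamma(z)$ for a unit $\theta\in\kk[z]/z^c$.
\end{prop}

\begin{proof}
Let $a=T_{nm}(X)$, on which $\gamma(z)=1$. The colimit of $\O_L\to\O_{tL}\to\cdots$ is the structure sheaf of the zero section. So $0_*a$ is a colimit of copies of $\BS(X)$, along maps that become invertible on $a$. By Lemma \ref{pure}, $\End(a)$ is the corresponding colimit of copies of $\End(X)$. By Lemma \ref{center}, $H^0\End(a)$ therefore lies between $\fa_r^{op}$ and its skew field of fractions. Moreover, $\End(a)$ is coconnective. Filtering by powers of $z$, we conclude that a morphism $\alpha:\Sigma_cX\to X$ is determined by $\alpha(z)|_a$.

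Every $x\in\fa_r$ is represented by an element of $U(\fp(\O))$ in the $r$-frame. So \eqref{eq:rho} gives $x\circ\varrho=\varrho\circ\Sigma_c(x)$. The coefficients of $\varrho(z)|_a$ thus commute with $\fa_r$, and by Lemma \ref{center} they are scalars. Call this series $\theta(z)$. Then $\varrho=\theta\gamma$. Finally $\theta(0)\neq0$, because $\rho_{nm}1\neq0$.
\end{proof}

\ssec{Full faithfulness}

\begin{prop}\label{ff}
The functor $T_d$ induces a fully faithful contravariant functor from $\C_{\geq d}/\C_{\geq d+1}$ to the compact objects of $\A_d$.
\end{prop}

\begin{proof}
Let $\varrho_j$ be the coefficient of $z^{j-nm}$ in $\varrho(z)$, for large $c$. By Proposition \ref{match}, the operator $\varrho_e$ is invertible on $T_e(X)$, and the $\varrho_j$ with $j<e$ are locally nilpotent on it. By \eqref{eq:ses} and induction, the same holds on $T_e(X^{(d)})$ for all $d$.

For $c=d-nm+1$, the morphism $\varrho$ on $X^{(d)}$ factors through $\Sigma_1X^{(d)}\simeq X^{(d)}$, where it is the endomorphism $\rho_d$. So $T(\rho_d)=\sigma\varrho_d$ for an automorphism $\sigma$. As $T(\rho_d)$ commutes with $\varrho_d$, we have $T(\rho_d)^k=\sigma^k\varrho_d^k$. Thus $T(\rho_d)$ is invertible on $T_d(X^{(d)})$ and locally nilpotent on $T_e(X^{(d)})$ for $e>d$. By \eqref{eq:ses} and induction, $T_e(X^{(d)})=0$ for $e<d$.

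Lemma \ref{pure} now shows that the telescope of $\rho_d$ on $\BS(X^{(d)})$ is $0_*T_d(X^{(d)})$. It also shows that this object is right orthogonal to $\BS(\C_{\geq d+1})$. The telescope differs from $\BS(X^{(d)})$ by a colimit of objects of $\BS(\C_{\geq d+1})$. So the morphisms from $X^{(d)}$ to $M\in\C_{\geq d}$ in the quotient are
$$
\Hom\big(\BS M,\ 0_*T_d(X^{(d)})\big)=\Hom\big(T_dM,\ T_d(X^{(d)})\big).
$$
The object $T_dM$ is compact, because $\Hom(T_dM,-)=\Hom(\BS M,0_*-)$ on $\A_d$.
\end{proof}

\ssec{Essential surjectivity}

\begin{prop}\label{surj}
The objects $T_d(X_{r,m}^{(d)})$ generate $\A$.
\end{prop}

\begin{proof}
Let $\A'$ be the subcategory that they generate. For $j<d$ the map $T(\rho_j)$ is locally nilpotent on $T_d(X^{(j)})$. By \eqref{eq:ses} and descending induction, $\A'$ contains all the objects \eqref{eq:T}. Invert the leading coefficient of the Wronskian. We find that $\A'$ contains $\iota_{r!}h_*\O_S$ for every map $h:S\to\Y_r$ from an affine scheme that factors through $\Op_r$.

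For a family $h:S\to\Conn$, the object $\iota_{r!}h_*\O_S$ is unchanged, up to a shift, if we gauge $h$ by a constant element of $G(\K)$. Indeed, the same object can be defined using any parahoric subgroup and any sufficiently large lattice in $\Conn$ stable under it. Enlarging the lattice is a regular embedding, and enlarging the parahoric is a smooth proper map. In both cases the left adjoint of pull-back is the push-forward, twisted by a shifted line bundle that is trivial on $S$. Any two parahorics are joined by a chain of inclusions, which proves the assertion. The object is obviously also unchanged by gauging with $G(\O)(S)$.

Every connection over a field has a cyclic vector, which by Zariski density can be taken in $\kk[t]^n$. The scheme $\Conn_r$ is quasi-compact. So it is the union of finitely many finitely presented locally closed affine subschemes $S$, on each of which some $v$ satisfies
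$$
(v,\nabla v,\dots,\nabla^{n-1}v)=k_1t^\mu k_2,\qquad k_1,k_2\in G(\O)(S),
$$
for a fixed coweight $\mu$. By the previous paragraph we may replace such a family by a family of opers. Hence $\iota_{r!}h_*\O_S\in\A'$ for each $S$. It follows that $\A'$ contains $\iota_{r!}$ of every push-forward from $\Conn_r$.

Since $\Y_r$ has finite cohomological dimension, each vector bundle on it is a retract of a finite truncation of its cobar resolution. So these push-forwards generate $\QCoh(\Y_r)$. The functors $\iota_r^*$ are jointly conservative, and therefore $\A'=\A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{kirillov} and Proposition \ref{quotient}, $\B$ is the direct sum of the ind-completions of the categories $\C_{\geq d}/\C_{\geq d+1}$, with one summand for each component of $\bG$. By Propositions \ref{ff} and \ref{surj}, $\A_d$ is the ind-completion of the opposite category. This is the required anti-equivalence on compact objects. It sends $\mathcal T_r$ to a shift of $T_0(X_{r,0})=\iota_{r!}\O_{\Y_r}$.

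Thus $\A$ is the dual of $\B$. The category $\Dm(\bG)$ is self-dual, and Whittaker invariants agree with coinvariants \cite{Be}. So the dual of $\B$ is the bi-Whittaker category for the opposite characters, which conjugation by the torus identifies with $\B$.
\end{proof}

\end{document}
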